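\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand{\Col}{\mathrm{Col}}
\newcommand{\EH}{\mathsf{EH}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rest}{{\restriction}}
\newcommand{\cat}{{}^\frown}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\Pt}{\mathrm{Pt}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cof}{cof}

\title{Intermediate Chromatic Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

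\begin{document}
\maketitle

\begin{abstract}
Galvin asked in 1973 whether a graph of infinite chromatic number must have subgraphs of all smaller chromatic numbers. Komj\'ath showed that a negative answer is consistent. We show that, relative to a huge cardinal, so is a positive answer, even for induced subgraphs and together with GCH.

The proof carries the method of Eskew and Hayut for consecutive dense ideals past the singular cardinals. In the resulting model, every Erd\H os--Hajnal graph $\EH(\lambda,\rho)$ has chromatic number at most $\rho^+$.
\end{abstract}

\section{Introduction}

Adding a vertex to a finite graph raises its chromatic number by at most one, so a finite graph has induced subgraphs of every smaller chromatic number. When the vertices of an infinite graph are added one at a time, the chromatic number may jump at a limit stage. Galvin \cite{Galvin} asked whether the intermediate values are nevertheless attained; see also \cite{KomjathSurvey}. He observed that for induced subgraphs this fails if $2^{\aleph_0}=2^{\aleph_1}<2^{\aleph_2}$. Komj\'ath \cite{Komjath} forced a graph of chromatic number $\aleph_2$ with no subgraph at all of chromatic number $\aleph_1$, while Shelah \cite{Shelah} proved a positive instance at $\aleph_2$ in $L$. To our knowledge, it has remained open whether the general statement is consistent.

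The size of a jump is controlled by a graph of Erd\H os and Hajnal \cite{ErdosHajnal}. For regular $\lambda$ and infinite $\rho$, the vertices of $\EH(\lambda,\rho)$ are the functions from $\lambda$ to $\rho$, and two functions are adjacent when they agree only on a bounded set. Foreman \cite{Foreman98} obtained a model in which $\chi(\EH(\omega_2,\omega))=\omega_1$. Eskew and Hayut \cite{EH} constructed dense ideals on all successors of regular cardinals, and deduced that $\chi(\EH(\omega_m,\omega_n))=\omega_{n+1}$ for $n\le m<\omega$ in their model. The deduction descends from a cardinal to its regular predecessor, so it does not reach $\aleph_{\omega+1}$. We obtain the upper bound everywhere (Theorem \ref{main}).

\begin{theorem*}[Main Theorem]
If ZFC is consistent with a huge cardinal, then ZFC + GCH is consistent with the statement that $\chi(\EH(\lambda,\rho))\le\rho^+$ for every regular $\lambda$ and every infinite $\rho$.
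\end{theorem*}

Galvin's problem is settled by Corollary \ref{galvin}:

\begin{corollary*}[Main Corollary]
Relative to a huge cardinal, it is consistent that for every graph $\Gamma$ and every cardinal $\rho\le\chi(\Gamma)$, some induced subgraph of $\Gamma$ has chromatic number exactly $\rho$.
\end{corollary*}

Thus both versions of the statement are independent of ZFC, granted the consistency of a huge cardinal. The argument draws on the following earlier work.
\begin{itemize}
\item The central idea comes from \cite{EH}, which builds on work of Shioya and on \cite{Eskew}. One collapses a large cardinal by generically gluing small closed posets, and retains just enough information about inverse limits to lift an embedding from below. We reformulate that information as a property of a chain of models, which makes it easy to preserve under further collapses.
\item Lemma \ref{transfer} is Woodin's transfer argument, as simplified in \cite{EH}, with one extra coordinate.
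\item Radin forcing \cite{Radin} with interleaved posets goes back to \cite{FW,Cummings}.
\item Our treatment of successors of singulars is related to the indecomposable ultrafilter of Ben-David and Magidor \cite{BDM}, and to Foreman's preservation of saturation properties by Prikry-type forcing \cite{Foreman83}.
\end{itemize}

The paper is arranged as follows. Section \ref{prelim} collects facts about closed posets. Section \ref{shioya} introduces layerings and the collapse that adds one. In Section \ref{ultra} we iterate this collapse and obtain generic ultrafilters that survive Levy collapses. In Section \ref{radin} we force over that model to make every limit cardinal a former measurable. Section \ref{graphs} contains the results on graphs, and Section \ref{questions} some questions.

Our references for forcing and large cardinals are \cite{Jech,Kanamori}. All models are transitive models of ZFC.

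\section{Preliminaries}\label{prelim}

In this section and the next, $\theta$ is regular and uncountable unless stated otherwise.

\subsection{Closed posets}

A poset is \emph{$\theta$-closed} if descending sequences of length $<\theta$ have lower bounds. A \emph{$\theta$-poset} is a separative poset in which they have infima. A subset of a $\theta$-poset is \emph{closed} if it is closed under these infima, and an order-preserving map is \emph{continuous} if it preserves them. A \emph{projection} is an order-preserving map $\pi$ with dense range such that whenever $r\le\pi(q)$, there is $q'\le q$ with $\pi(q')\le r$. We write $\Col(\theta,{<}\mu)$ for the ${<}\theta$-support product of the posets $\Col(\theta,\xi)$, $2\le\xi<\mu$.

Proofs of the next two facts can be found in \cite[Section 2.1]{EH}.

\begin{fact}\label{closed}
In a $\theta$-poset, directed sets of size $<\theta$ have infima. Closed sets are closed under these infima, and continuous maps preserve them. An intersection of fewer than $\theta$ closed dense sets is closed and dense. So is the preimage of a closed dense set under a continuous projection.
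\end{fact}

\begin{fact}[McAloon]\label{mcaloon}
Let $\theta\ge\omega$ be regular and let $\mu>\theta$ be a cardinal. A $\theta$-closed poset of size $\mu$ which forces $|\mu|=\theta$ is equivalent to $\Col(\theta,\mu)$.
\end{fact}

Consider the game in which two players build a descending sequence, with Player I moving first in every round, including limit rounds. A poset is \emph{strongly $\theta$-strategically closed} if II has a strategy that keeps the game going for $\theta$ rounds. The following known variant of Fact \ref{mcaloon} is also used in \cite[Section 4]{EH}.

\begin{lemma}\label{strategic}
If $P$ is strongly $\theta$-strategically closed, $\mu=\mu^{<\theta}>\theta$ and $|P|\le\mu$, then $P\times\Col(\theta,\mu)$ is equivalent to $\Col(\theta,\mu)$.
\end{lemma}

\begin{proof}
Fix a strategy for II in the product, and a name $\dot f$ for a surjection from $\theta$ onto the generic filter. Choose maximal antichains $T_i$ for $i<\theta$, each refining the earlier ones. To each $t\in T_i$ attach a run of the strategy which extends the runs attached to the predecessors of $t$ and ends with II playing $t$. Require that $t$ decides $\dot f(i)$ and lies below its value. This is possible because densely many conditions lie below a branch through the earlier levels, and any such condition is a legal move for I.

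The tree $\bigcup_iT_i$ is $\theta$-closed. It is dense: given $r$, some extension forces $\dot f(i)=r$ for some $i$, and a member of $T_i$ compatible with that extension lies below $r$. Now apply Fact \ref{mcaloon}.
\end{proof}

For models $A,B$, write $A\sqsubset_\theta B$ if $B$ is a $\Col(\theta,\mu)$-generic extension of $A$, where $A\models\mu=\mu^{<\theta}>\theta$. This relation is irreflexive and, by Fact \ref{mcaloon}, transitive. We drop the subscript when it is clear.

\begin{lemma}\label{down}
Suppose $\theta<\kappa=\kappa^{<\theta}$, $A\sqsubset_\kappa B$, and $g\subseteq\Col(\theta,\kappa)$ is generic over $B$. Then $A[g]\sqsubset_\theta B[g]$.
\end{lemma}

\begin{proof}
In $A[g]$, the poset $\Col(\kappa,\mu)^A$ is $\theta$-closed, has size $\mu$, and collapses $\mu$ to $\theta$.
\end{proof}

\subsection{Links}

Fix a model $W$ and a generic extension $N$ with no new sequences of ordinals of length $<\theta$. A \emph{pair} is $a=(P,g)$, where $P$ is a $\theta$-poset of $W$ and $g\in N$ is $P$-generic over $W$. A \emph{base} for $a$ is a set in $W$ which is closed and dense in $P\rest p$ for some $p\in g$. By Fact \ref{closed}, an intersection of fewer than $\theta$ bases contains a base.

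\begin{definition}
A \emph{link} from $b=(Q,h)$ to $a=(P,g)$ is a continuous map $\pi\in W$ from a base for $b$ into $P$ such that, for some name $\dot g$ with $\dot g^h=g$:
\begin{enumerate}
\item every $q\in\dom\pi$ forces that $\dot g$ is $W$-generic and contains $\pi(q)$;
\item if $r\le\pi(q)$, then $\pi(q')\le r$ for some $q'\le q$ in $\dom\pi$;
\item the preimage of each base for $a$ contains a base for $b$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{links}
If $W[g]\sqsubset W[h]$, then there is a link from $b$ to $a$. For any link $\pi$ from $b$ to $a$, the set $\pi[h\cap\dom\pi]$ generates $g$. Two such links agree on a base. A composition of links, restricted to a base, is a link.
\end{lemma}

\begin{proof}
Write $W[h]=W[g\times e]$ with $e\subseteq\Col(\theta,\mu)$. Since the two extensions coincide, the Boolean completions of $Q$ and $P\times\Col(\theta,\mu)$ have cones which are isomorphic in $W$, by a map carrying $h$ to $g\times e$ \cite{Grigorieff}. Identify these cones, and work below a member of $h$. Both posets are dense there and closed under meets of descending sequences of length $<\theta$. By alternating $\omega$ times, we see that their intersection is a base. Let $\pi$ be the first coordinate map on it. Clauses (1) and (2) are clear, and (3) follows by intersecting with $D\times\Col(\theta,\mu)$ for the given base $D$.

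For any link, (1), (2) and separativity show that $\pi(q)$ is the least condition which $q$ forces into $\dot g$. This gives the second assertion. It also gives the third, by working below a member of $h$ that forces the two names to be equal. For a composition, restrict to a base inside its domain, which exists by (3), and compose the names.
\end{proof}

\subsection{Inverse limits}

A \emph{$\theta$-system} is a sequence $\la P_\zeta:\zeta\le\gamma\ra$ of $\theta$-posets with commuting continuous projections $p\mapsto p\rest\zeta$, such that $P_\eta$ is the inverse limit of its predecessors whenever $\eta\le\gamma$ is a limit of cofinality $<\theta$. The posets $\Col(\theta,{<}\zeta)$ form an example. A generic $h\subseteq P_\gamma$ induces generics $h\rest\zeta$, and the projections are links between the resulting pairs.

\begin{definition}
Let $\la A_\xi:\xi<\eta\ra$ be a $\sqsubset$-increasing chain of extensions of $W$, with $\eta$ a limit. A \emph{presentation} of the chain is a $\theta$-system in $W$, together with a $W$-generic $h\subseteq P_\gamma$, such that
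\[\forall\xi<\eta\ \exists\zeta<\gamma\ (A_\xi\sqsubset W[h\rest\zeta])\quad\text{and}\quad\forall\zeta<\gamma\ \exists\xi<\eta\ (W[h\rest\zeta]\sqsubset A_\xi).\]
\end{definition}

Two chains with a common cofinal subchain have the same presentations.

\begin{lemma}\label{invariance}
In $N$, let $h$ present a chain. Let $\rho<\theta$ be a limit ordinal, and let $\la\mu_i:i<\rho\ra$ increase to $\mu$. Suppose $k_i\subseteq\Col(\theta,{<}\mu_i)$ are $W$-generic filters which cohere under restriction, and the models $W[k_i]$ form a cofinal subchain. Then the $k_i$ extend to a $W$-generic $k\subseteq\Col(\theta,{<}\mu)$ with $W[k]=W[h]$.
\end{lemma}

\begin{proof}
After thinning out, there are $\zeta_i$ with $W[k_i]\sqsubset W[h\rest\zeta_i]\sqsubset W[k_{i+1}]$. They are cofinal in $\gamma$, so $P_\gamma$ is the inverse limit of the $P_{\zeta_i}$. List the pairs $(\Col(\theta,{<}\mu_i),k_i)$ and $(P_{\zeta_i},h\rest\zeta_i)$ in increasing order. Fix a link from each pair to each earlier one, using restriction between pairs of the same kind. By Lemma \ref{links}, we can recursively choose bases so that the links map bases into bases and commute on them. These choices form a sequence in $W$.

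Let $T_0$ be the set of $p\in\Col(\theta,{<}\mu)$ with every $p\rest\mu_i$ in the chosen base. Define $T_1\subseteq P_\gamma$ likewise. Both are isomorphic to the set of threads through the whole list of bases, and hence to each other. By Fact \ref{closed}, each is dense below each of its members, and $h$ meets $T_1$. So $h\cap T_1$ corresponds to a generic filter on $T_0$, which generates a generic $k$ with $W[k]=W[h]$. The links send $h\rest\zeta_i$ into $k_i$, so $k\rest\mu_i=k_i$.
\end{proof}

\section{Layered Shioya forcing}\label{shioya}

The following notion takes the place of the uniformization of \cite{EH}.

\begin{definition}
Let $\lambda>\theta$ be inaccessible in $W$. A sequence $\vec x=\la x_\xi:\xi<\eta\ra$ of bounded subsets of $\lambda$ is \emph{$\theta$-layered below $\lambda$} if:
\begin{enumerate}
\item $W\sqsubset W[x_\xi]$ and $\vec x\rest\xi\in W[x_\xi]$ for all $\xi$;
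\item $W[x_{\xi'}]\sqsubset W[x_\xi]$ for $\xi'<\xi$;
\item for limit $\xi<\eta$, the chain $\la W[x_{\xi'}]:\xi'<\xi\ra$ has a presentation $h$ with $W[h]\sqsubset W[x_\xi]$.
\end{enumerate}
All witnessing posets and systems must have rank $<\lambda$. A \emph{$\theta$-layering of $N$ over $W$} of length $\lambda$ is such a sequence in $N$, with $\eta=\lambda$, for which every $\theta$-sequence of ordinals of $N$ lies in some $W[x_\xi]$.
\end{definition}

If there is such a layering, then $N\models 2^\theta=\theta^+=\lambda$, and $N$ has no new sequences of ordinals of length $<\theta$. The point of the definition is that layerings pass to smaller cardinals.

\begin{lemma}[Inheritance]\label{inherit}
Let $\vec y$ be a $\kappa$-layering of $N$ over $W'$ of length $\lambda$, where $\theta<\kappa=\kappa^{<\theta}$. Let $g\subseteq\Col(\theta,\kappa)$ be generic over $N$, and suppose $W\sqsubset_\theta W'[g]$ by a poset of size $<\lambda$. Then $N[g]$ has a $\theta$-layering $\vec z$ over $W$ of length $\lambda$, with $W'[g]\sqsubset_\theta W[z_0]$.
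\end{lemma}

\begin{proof}
Write $W'[g]=W[e]$ with $e\subseteq\Col(\theta,\mu)$. Let $z_\xi$ code $e$ and $y_\xi$ in a fixed way, so that $W[z_\xi]=W'[y_\xi][g]$. Clauses (1) and (2) and the last assertion follow from Lemma \ref{down}.

For (3), take the given presentation $(\vec P,h)$ at $\xi$. As $g$ adds no sequences of length $<\theta$, $\vec P$ is a $\theta$-system in $W[e]$. Choose a name for it which is forced to be a $\theta$-system. The iterations $\Col(\theta,\mu)*\dot P_\zeta$ then form a $\theta$-system in $W$; note that the first coordinate of a thread is constant. By Lemma \ref{down}, $e*h$ is the required presentation.

Finally, a $\theta$-sequence of ordinals in $N[g]$ has a name of size $\kappa$, which lies in some $W'[y_\xi]$.
\end{proof}

Given a $\theta$-layering $\vec y$ of $N$ of length $\lambda$, let $\bbC(\vec y)$ consist of the layered sequences in $N$ of successor length $<\lambda$ whose last term is some $y_\xi$. Order it by end-extension.

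\begin{lemma}\label{Cclosed}
$\bbC(\vec y)$ is $\lambda$-closed in $N$.
\end{lemma}

\begin{proof}
Let $c$ be the union of a strictly descending sequence of limit length $<\lambda$, with last terms $y_{\xi_i}$. The presentation of $\vec y$ at $\xi=\sup_i\xi_i$ also presents $c$. So we may append $y_{\xi'}$ for any $\xi'\ge\xi$ with $c\in W[y_{\xi'}]$.
\end{proof}

\begin{definition}
Let $\kappa>\theta$ be inaccessible in $W$. A condition of $\bbS(\theta,\kappa)$ is a pair $(\bbA,\dot c)\in V_\kappa$ such that:
\begin{enumerate}
\item $\bbA$ is a complete Boolean algebra;
\item $\dot c$ is an $\bbA$-name for a sequence of a fixed successor length which is $\theta$-layered below $\kappa$;
\item the values $\|\beta\in\dot c(\xi)\|$ completely generate $\bbA$.
\end{enumerate}
A sequence \emph{realizes} $(\bbA,\dot c)$ if it has an initial segment of the form $\dot c^k$, with $k\subseteq\bbA$ generic over $W$. Put $(\bbA',\dot c')\le(\bbA,\dot c)$ if $\bbA'$ forces that $\dot c'$ realizes $(\bbA,\dot c)$.
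\end{definition}

By (3), the filter $k$ is unique, and $W[k]=W[\dot c^k]$. Every layered sequence $c$ of successor length $<\kappa$ equals $\dot c^k$ for some condition: take a name for $c$, restrict to a condition forcing that it is layered and deciding its length, and pass to the subalgebra it generates. We can also arrange that $\bbA$ forces any given statement about $c$ which holds in $W[c]$. It follows that for a layered $C$, the set $G_C$ of conditions realized by $C$ is a filter. It determines $C$, since $\beta\in C(\xi)$ if and only if some member of $G_C$ has $\|\beta\in\dot c(\xi)\|=1$.

\begin{lemma}\label{build}
Let $\vec y$ be a $\theta$-layering of $N$ over $W$ of length $\lambda$, and let $\mathcal D\in W$ be a family of at most $\lambda$ dense open subsets of $\bbS(\theta,\lambda)$. Every member of $\bbC(\vec y)$ extends to a layered $C\in N$ which contains unboundedly many $y_\xi$, and such that $G_C$ meets every member of $\mathcal D$.
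\end{lemma}

\begin{proof}
By Lemma \ref{Cclosed}, it suffices to extend a given $c\in\bbC(\vec y)$ so that it realizes a member of a given $D\in\mathcal D$. Write $c=\dot c^k$ for a condition $(\bbA,\dot c)$. For each nonzero $a\in\bbA$ there is $(\bbA',\dot c')\in D$ below $(\bbA\rest a,\dot c)$. The name for the realizing filter gives a complete embedding of $\bbA\rest a'$ into $\bbA'$, for some nonzero $a'\le a$. By genericity, we may choose these objects with $a'\in k$.

Forcing with $\bbA'/k$ over $W[c]$ adds $c'\supseteq c$ realizing $(\bbA',\dot c')$. If $c'=c$ we are done. Otherwise $W[c']$ is a $\Col(\theta,\mu)$-extension of $W[c]$ for some $\mu<\lambda$. By homogeneity, every $\Col(\theta,\mu)$-extension of $W[c]$ is generated by such a $c'$. For large $\xi$, the model $W[y_\xi]$ extends $W[c]$ by some $\Col(\theta,\mu')$ with $\mu'>\mu$, equivalently by $\Col(\theta,\mu)\times\Col(\theta,\mu')$. So we can find $c'$ with $W[c']\sqsubset W[y_\xi]$. Then $c'\cat y_\xi$ is as required.
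\end{proof}

To analyze $\bbS=\bbS(\theta,\kappa)$, we compare it with the Levy collapse. In $W$, fix cardinals $\mu_\xi<\kappa$ for $\xi<\kappa$ such that $\mu_\xi^{<\theta}=\mu_\xi>2^{\theta+\sup_{\xi'<\xi}\mu_{\xi'}}$. Let $\bbL_\xi=\Col(\theta,{<}\mu_\xi+1)$. For generic $H\subseteq\Col(\theta,{<}\kappa)$, let $y_\xi$ code $H\cap\bbL_\xi$ in a fixed way. Then $\vec y$ is a $\theta$-layering of $W[H]$, with initial segments of $H$ as presentations. Let $\bbC=\bbC(\vec y)$.

Let $\bbD$ be the set of $(p,\dot c)\in\Col(\theta,{<}\kappa)*\dot\bbC$ such that, for some $\xi$, $p\in\bbL_\xi$, $\dot c\in V_\kappa$ is an $\bbL_\xi$-name, and $p$ decides the length of $\dot c$ and forces its last term to be $\dot y_\xi$. This set is dense, hence $\theta$-closed. The map
\[t(p,\dot c)=(\mathcal B(\bbL_\xi)\rest p,\ \dot c)\]
from $\bbD$ to $\bbS$ is order-preserving.

\begin{lemma}\label{lift}
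Suppose $0\le\rho<\theta$, $\la d_i:i<\rho\ra$ is descending in $\bbD$, and $s\le t(d_i)$ for all $i$. Then the $d_i$ have a lower bound $d\in\bbD$ with $t(d)\le s$.
\end{lemma}

\begin{proof}
Let $d_i=(p_i,\dot c_i)$, with witness $\xi_i$. Force with the algebra of $s$, obtaining a sequence $c$. It realizes $t(d_i)$ through a generic $k_i\subseteq\bbL_{\xi_i}$ containing $p_i$. By uniqueness, the $k_i$ cohere.

They extend to a generic $k$ for an initial segment of the Levy collapse, with $W[k]=W[c]$ or $W[k]\sqsubset W[c]$. This is clear if $\rho=0$ or if the $\xi_i$ are eventually constant. Otherwise the lengths of the $\dot c_i$ converge to a limit ordinal $\eta$ below the length of $c$, and we apply Lemma \ref{invariance} to the presentation of $c\rest\eta$.

Take $\xi$ large. Over $W[k]$, the rest of $\bbL_\xi$ is equivalent to the product of $\Col(\theta,\mu_\xi)$ with the forcing that leads to $W[c]$. So by forcing further, we can extend $k$ to a generic $H$ with $W[c]\sqsubset W[y_\xi]$. Then $c\cat y_\xi$ belongs to $\bbC$, extends each $\dot c_i^H$, and realizes $s$. Let $\dot c$ be an $\bbL_\xi$-name for it. Let $p\in H\cap\bbL_\xi$ lie below all $p_i$, force these facts, and decide the length. Put $d=(p,\dot c)$.
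\end{proof}

\begin{lemma}\label{S}
$\bbS(\theta,\kappa)$ is strongly $\theta$-strategically closed. Its generic filter is $G_C$ for a $\theta$-layering $C$ of $W[G_C]=W[C]$ over $W$, of length $\kappa$. If $g\subseteq\Col(\theta,\kappa)$ is generic over $W[C]$, then $W\sqsubset W[C][g]$, and $C$ has a presentation $H\subseteq\Col(\theta,{<}\kappa)$ with $W[H]\sqsubset W[C][g]$.
\end{lemma}

\begin{proof}
Player II answers each move with some $t(d_i)$, using Lemma \ref{lift} to keep the $d_i$ descending. The game survives limit rounds because $\bbD$ is $\theta$-closed.

By Lemma \ref{lift}, $t$ is a projection. So every generic $G\subseteq\bbS$ is induced by a generic $H*C$ for $\Col(\theta,{<}\kappa)*\dot\bbC$. The filter $G_C$ contains $G$, and thus equals it. By Lemma \ref{Cclosed}, each $\theta$-sequence of ordinals in $W[H][C]$ lies in some $W[y_\xi]$. Since $C$ contains unboundedly many $y_\xi$, it is a layering, and $H$ presents it.

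The quotient $t^{-1}[G]$ is $\theta$-closed in $W[C]$. Indeed, a short descending sequence $\la d_i\ra$ in it belongs to $W$, and some $s\in G$ lies below all $t(d_i)$. By Lemma \ref{lift}, the images of lower bounds of the sequence are dense below $s$. Fact \ref{mcaloon} now lets us write $W[C][g]=W[H][C][g']$, with $g'$ generic for $\Col(\theta,\kappa)$. By the same fact, this model is a $\Col(\theta,\kappa)$-extension of $W[H]$, and also of $W$.
\end{proof}

\section{Generic ultrafilters}\label{ultra}

The next lemma is our form of the master sequence construction of \cite[Section 5]{EH}.

\begin{lemma}[Master sequences]\label{master}
Let $\vec y$ be a $\kappa$-layering of $N$ over $W$ of length $\lambda$. Suppose that a generic extension $N^*$ of $N$ has an elementary embedding $j:W\to M$ with critical point $\kappa$ and $j(\kappa)\ge\lambda$, where $M$ is closed under sequences of length $<\lambda$ from $N^*$. Let $Z\in W$ have size $\kappa$, and let $u\in j(Z)$.

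Then $N^*$ contains an ultrafilter $U$ on $\mathcal P(Z)^N$ with the following property. For each $\xi$, $j$ extends generically to an elementary embedding $j_\xi$ of $W[y_\xi]$ into a $j(\kappa)$-closed extension of $M$, such that
\[U\cap W[y_\xi]=\{X\subseteq Z:u\in j_\xi(X)\}.\]
\end{lemma}

\begin{proof}
For a pair $a=(P,g)$ with $P$ a $\kappa$-poset in $V_\lambda^W$, put
\[m_a=\inf j[g],\qquad E_a=\bigcap\{j(D):D\text{ is a base for }a\}.\]
There are fewer than $\lambda$ bases. So $m_a$ exists, and $E_a\in M$ is a closed dense subset of $j(P)\rest m_a$.

If $\pi$ is a link from $b$ to $a$, then $j(\pi)$ restricts to a continuous map $\sigma_{ba}:E_b\to E_a$. By Lemma \ref{links}, these maps do not depend on the choice of links, and they commute. By the same lemma and Fact \ref{closed}, $m_b\in\dom j(\pi)$ and $j(\pi)(m_b)=m_a$. Hence the range of $\sigma_{ba}$ is dense in $E_a$.

Choose pairs $a_\xi=(P_\xi,g_\xi)$ with $W[g_\xi]=W[y_\xi]$. We construct $r_\xi\in E_{a_\xi}$ such that:
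\begin{enumerate}
\item $\sigma_{a_\xi a_{\xi'}}(r_\xi)\le r_{\xi'}$ for $\xi'<\xi$;
\item $r_\xi$ decides whether $u\in j(\dot X)$, for every nice $P_\xi$-name $\dot X\in W$ for a subset of $Z$.
\end{enumerate}
There are fewer than $\lambda$ such names, so (2) can always be obtained by strengthening. At successor stages, (1) follows from the density of the range.

At a limit $\xi$, let $\la R_\zeta:\zeta\le\gamma\ra$ and $h$ be the presentation, and put $b_\zeta=(R_\zeta,h\rest\zeta)$. For $\zeta<\gamma$, the conditions $\sigma_{a_{\xi'}b_\zeta}(r_{\xi'})$ are defined for all large $\xi'<\xi$, and they descend. Let $s_\zeta\in E_{b_\zeta}$ be their infimum. By continuity, $\la s_\zeta:\zeta<\gamma\ra\in M$ is a thread through $j(\vec R)$ along $j[\gamma]$. The ordinal $\gamma'=\sup j[\gamma]$ has cofinality $<j(\kappa)$ in $M$, so the thread has a limit $s\in j(\vec R)_{\gamma'}$.

Since $m_{b_\gamma}\rest j(\zeta)=m_{b_\zeta}$ for each $\zeta$, we have $s\le m_{b_\gamma}\rest\gamma'$. Thus there is $s'\in E_{b_\gamma}$ with $s'\rest\gamma'\le s$. Choose $r_\xi$ with $\sigma_{a_\xi b_\gamma}(r_\xi)\le s'$. Each $\sigma_{a_\xi a_{\xi'}}$ factors through some $b_\zeta$ with $\zeta<\gamma$, so (1) holds.

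Let $k\subseteq j(P_\xi)$ be generic with $r_\xi\in k$. Then $j[g_\xi]\subseteq k$, so $j$ lifts to $j_\xi:W[g_\xi]\to M[k]$. By (2), the ultrafilter $U_\xi=\{X:u\in j_\xi(X)\}$ does not depend on $k$. By (1) and the first clause in the definition of a link, $r_{\xi'}\in j_\xi(g_{\xi'})$ for $\xi'<\xi$. Hence $U_{\xi'}\subseteq U_\xi$, and we let $U=\bigcup_\xi U_\xi$.
\end{proof}

Any $\kappa$-sequence of subsets of $Z$ in $N$ lies in a single $W[y_\xi]$. In particular, $U$ is $\kappa$-complete for sequences from $N$.

We now fix a huge cardinal $\delta$, with a witnessing embedding $j^*:V\to M^*$. By reflection, there is an unbounded set $\Omega_0\subseteq\delta$ of inaccessibles such that for all $\kappa<\lambda$ in $\Omega_0$ there is $j:V\to M$ with critical point $\kappa$ and
\[j(\kappa)=\lambda,\qquad M^{<\lambda}\subseteq M,\qquad j(\lambda)<\lambda^+;\]
see \cite[Theorem 24.11]{Kanamori} and \cite[Sections 5 and 6]{EH}. Let $\Omega=j^*(\Omega_0)$. Let $\Lambda$ be the set of Mahlo limit points of $\Omega$ below $j^*(\delta)$, and write $\alpha^*=\min(\Omega\setminus(\alpha+1))$. Note that $\delta\in\Lambda=j^*(\Lambda\cap\delta)$.

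Consider the Easton support iteration which forces with $\bbS(\alpha,\alpha^*)$ at each $\alpha\in\Lambda$. Let $G_\alpha$ denote the generic below $\alpha$, and $C_\alpha$ the layering added at $\alpha$. The iteration below $\alpha\in\Lambda$ is $\alpha$-c.c.\ and has size at most $\alpha$. Any segment of the iteration beginning just after stage $\alpha$ is strongly $\alpha'$-strategically closed, where $\alpha'$ is the next member of $\Lambda$: Player II follows the strategy of Lemma \ref{S} at each coordinate, from the round in which it enters the support. Put
\[V'=V[G_\delta][C_\delta].\]
In $V'$, each $\alpha\le\delta$ in $\Lambda$ is inaccessible, and $2^\alpha=\alpha^+=\alpha^*$.

Let $(*)_\alpha$ be the conjunction of the following statements:
\begin{itemize}
\item $\diamondsuit_{\alpha^+}(\cof(\alpha))$ holds.
\item $\Col(\alpha,\alpha^+)$ adds an ultrafilter on the ground model's $\mathcal P(\alpha^+)$ which contains the cobounded sets and is closed under intersections of ground model sequences of length $\alpha$.
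\end{itemize}

\begin{theorem}\label{prepared}
If $\alpha<\beta<\delta$ are in $\Lambda$ and $e\subseteq\Col(\alpha^+,\beta)$ is generic over $V'$, then $(*)_\alpha$ holds in $V'[e]$.
\end{theorem}

\begin{proof}
The diamond sequence is added by $e$, since $e$ adds a Cohen subset of $\alpha^+$. Put $\kappa=\alpha^*$, $\lambda=\beta^*$, $W=V[G_\alpha]$, $W_1=W[C_\alpha]$, and $N=V[G_\beta][C_\beta][e]$. The models $N$ and $V'[e]$ have the same subsets of $\kappa$, so we may work over $N$.

By Lemma \ref{strategic}, $W_1\sqsubset_\kappa V[G_\beta][e]$. Applying Lemma \ref{inherit} to $C_\beta$, we get a $\kappa$-layering $\vec y$ of $N$ over $W_1$ of length $\lambda$. Let $g\subseteq\Col(\alpha,\kappa)$ be generic over $N$. By Lemma \ref{S}, $W\sqsubset_\alpha W_1[g]$. A second application of Lemma \ref{inherit} gives an $\alpha$-layering $\vec z$ of $N[g]$ over $W$, with $W_1[g]\sqsubset_\alpha W[z_0]$. By the last assertion of Lemma \ref{S}, $C_\alpha\cat z_0\in\bbC(\vec z)$.

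The embedding for $\kappa<\lambda$ lifts through the small forcing below $\alpha$; call the lift $j:W\to M$. It fixes $\bbS(\alpha,\kappa)$ pointwise and maps this poset to $\bbS(\alpha,\lambda)^W$. Since $j(\lambda)<\lambda^+$, the model $M$ contains only $\lambda$ many dense subsets of the latter. Lemma \ref{build} yields $C'\supseteq C_\alpha$ in $N[g]$ such that $G_{C'}$ is $M$-generic and $C'$ contains unboundedly many $z_\xi$. As $G_{C_\alpha}\subseteq G_{C'}$, we can lift again to $j:W_1\to M[C']$.

A sequence of ordinals of length $<\lambda$ in $N[g]$ lies in some $W[z_\xi]$. It therefore has a name of size $<\lambda$, which belongs to $M$, and so the sequence lies in $M[C']$. Now apply Lemma \ref{master} to $\vec y$ and $j$, with $Z=u=\kappa$.
\end{proof}

\section{Radin forcing with collapses}\label{radin}

We work in $V'$. Our presentation follows the usual pattern \cite{Cummings,Gitik}, and we give the proofs since we need this particular version.

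\subsection{Points}

By recursion on $\kappa\le\delta$ in $\Lambda$, we define the \emph{points} $w$ with $\kappa_w=\kappa$. Let $\Pt_\kappa\subseteq V_\kappa$ be the set of points $v$ with $\kappa_v<\kappa$.

A \emph{constraint} is a function $H$ on $\Pt_\kappa$ with $H(v)\in\Col(\kappa_v^+,\kappa)$. For a constraint $H$ or a set $X\subseteq\Pt_\kappa$, write $H\rest v$ and $X\rest v$ for the restrictions to $\Pt_{\kappa_v}$. A \emph{guide} is a set $K$ of constraints such that:
\begin{itemize}
\item[(K1)] Given dense open $D_v\subseteq\Col(\kappa_v^+,\kappa)$, some $H\in K$ has $H(v)\in D_v$ for all $v$.
\item[(K2)] Given $H_x\in K$ for $x\in V_\kappa$, there are $H\in K$ and a club $E\subseteq\kappa$ such that $H(v)\le H_x(v)$ whenever $\kappa_v\in E$ and $x\in V_{\kappa_v}$.
\end{itemize}
Guides exist because $2^\kappa=\kappa^+$. Build a sequence $\la H_\zeta:\zeta<\kappa^+\ra$ which descends modulo clubs, meeting one sequence of dense sets at each step. To continue at stage $\zeta$, list $\zeta$ as $\la\zeta_i:i<\kappa\ra$. For $\kappa_v$ in a club, the conditions $H_{\zeta_i}(v)$ with $i<\kappa_v$ are pairwise comparable, and we take their union.

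\begin{definition}
A \emph{point} at $\kappa$ is $w=(\kappa,K_w,\la U_\tau:\tau<o(w)\ra)$, where $K_w$ is a guide, $o(w)<\kappa^{++}$, and each $U_\tau$ is a $\kappa$-complete nonprincipal ultrafilter on $\Pt_\kappa$ satisfying:
\begin{itemize}
\item[(P1)] Every function $f$ with $f(v)\in V_{\kappa_v}$ is constant on a set in $U_\tau$.
\item[(P2)] For $X\subseteq\Pt_\kappa$, $\{v:X\rest v\in F_v\}\in U_\tau$ if and only if $X\in U_\sigma$ for all $\sigma<\tau$.
\item[(P3)] For constraints $H$, $\{v:H\rest v\in K_v\}\in U_\tau$ if and only if $H\in K_w$.
\end{itemize}
Here $F_w=\bigcap_\tau U_\tau$, which is the full power set if $o(w)=0$. A set is \emph{$w$-positive} if it belongs to some $U_\tau$.
\end{definition}

By (P1), $F_w$ is closed under diagonal intersections and contains $\{v:\kappa_v\in E\}$ for every club $E$. Also, given $X_v\subseteq V_{\kappa_v}$, there is $X\subseteq V_\kappa$ with $X\cap V_{\kappa_v}=X_v$ for $U_\tau$-almost all $v$.

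\begin{lemma}\label{repeat}
There are a point $w^*$ at $\delta$ with $o(w^*)>0$ and an ultrafilter $U^*\supseteq F_{w^*}$ such that appending $U^*$ to $w^*$ gives a point.
\end{lemma}

\begin{proof}
We first show that any point $u$ at $\delta$ can be lengthened. Force over $V'$ with the rest of the iteration up to $j^*(\delta)$, obtaining $N^*$. Then $j^*$ lifts to an embedding $j$ of $V[G_\delta]$, whose target is closed under $\delta^*$-sequences from $N^*$. This target, $N^*$ and $V'$ agree up to the next member of $\Lambda$ above $\delta$. Thus $u\in j(\Pt_\delta)$.

Apply Lemma \ref{master} to $C_\delta$, with $Z=\Pt_\delta$. The resulting ultrafilter lies in $V'$. Each $j_\xi$ fixes $V_\delta$ pointwise, and its target has the same $V_\delta$. So (P1) holds. Since $j_\xi(X)\rest u=X$ and $j_\xi(H)\rest u=H$, (P2) and (P3) hold as well.

Start with a guide at $\delta$ and append ultrafilters for $\delta^{++}$ steps. The associated filters decrease, and there are only $\delta^+$ subsets of $\Pt_\delta$. So at some step the filter does not change.
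\end{proof}

\subsection{The forcing}

A \emph{block} above a regular cardinal $\mu$ is a tuple $b=(c,w,A,H)$, where $w$ is a point with $\kappa_w>\mu$, $c\in\Col(\mu,\kappa_w)$, $A\in F_w$ and $H\in K_w$. We require that $A$ contain only points above $\mu$, and that $A$ be empty if $o(w)=0$. When we write down a block, we tacitly shrink $A$ to meet these two requirements.

A condition of $\bbR(w)$ is a finite sequence of blocks $b_i=(c_i,w_i,A_i,H_i)$, $i\le n$, where $b_0$ is above $\omega$, $b_{i+1}$ is above $\kappa_{w_i}^+$, and $w_n=w$. To extend a condition, we replace each of its blocks $(c,v,A,H)$ by blocks $(c_k,v_k,A_k,H_k)$, $k\le m$, such that:
\begin{itemize}
\item $v_m=v$ and $c_0\supseteq c$;
\item for $k<m$, $v_k\in A$ and $c_{k+1}\supseteq H(v_k)$;
\item for $k\le m$, $A_k\subseteq A$ and $H_k(u)\supseteq H(u)$ for all $u\in A_k$.
\end{itemize}
If $m=0$, the block is \emph{directly} extended. By (K2), direct extension of blocks above $\mu$ is $\mu$-closed. By (P2) and (P3), the points $u\in A$ with $c\in V_{\kappa_u}$, $A\rest u\in F_u$ and $H\rest u\in K_u$ form a set in $F_v$. Such a point can be \emph{inserted}, replacing the block by
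\[(c,u,A\rest u,H\rest u),\ (H(u),v,A,H).\]

The \emph{stem} of a condition is $\la c_0,w_0,\dots,w_{n-1},c_n\ra$. Two conditions with the same stem have a common extension with that stem. So $\bbR(w)$ is $\kappa_w^+$-c.c., and it has size at most $\kappa_w^+$.

Below a condition in which $v$ occurs, the forcing is the product of a cone of $\bbR(v)$ with the blocks above $v$. Thus a generic $G$ induces a generic $G_v\subseteq\bbR(v)$ for each point $v$ that occurs in it. The usual density arguments show that the cardinals $\kappa_v$ of these points form a closed set, whose limit points are those with $o(v)>0$. If $o(v)=0$, the block of $v$ contributes just a generic for $\Col(\mu,\kappa_v)$.

\begin{lemma}\label{prikry}
For every $p\in\bbR(w)$ and every sentence $\varphi$, some extension of $p$ decides $\varphi$ and extends the last block of $p$ directly.
\end{lemma}

\begin{proof}
We may assume $o(w)>0$. Say that a stem forces a sentence if some condition with that stem does. For each stem $s$ deciding $\varphi$, fix a witness, and let $A_s,H_s$ come from its last block.

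For $v\in\Pt_{\kappa_w}$, let $D_v$ be the set of $c\in\Col(\kappa_v^+,\kappa_w)$ with the following property: for every stem $s\in V_{\kappa_v}$, if $s\cat v\cat c'$ decides $\varphi$ for some $c'\le c$, then so does $s\cat v\cat c$. There are at most $\kappa_v$ such stems, so $D_v$ is dense and open. Directly extend the last block of $p$ so that its components $A,H$ satisfy, for all $v\in A$:
\begin{itemize}
\item $H(v)\in D_v$ and $H\rest v\subseteq V_{\kappa_v}$;
\item $v\in A_s$ and $H(v)\le H_s(v)$ for all stems $s\in V_{\kappa_v}$ deciding $\varphi$.
\end{itemize}
Let $X_s^+$ be the set of $v\in A$ such that $s\in V_{\kappa_v}$ and $s\cat v\cat H(v)$ forces $\varphi$. Define $X_s^-$ likewise for $\neg\varphi$. By diagonal intersection, we may shrink $A$ to a set $A'$ that is disjoint from each $X_s^\pm$ which is not $w$-positive. Call the resulting condition $p'$.

Among the extensions of $p'$ that decide $\varphi$, let $q$ add the fewest points to the last block. Say $q\Vdash\varphi$. Suppose that it adds at least one, and write its stem as $s\cat v\cat c'$. Then $v\in A'\cap X_s^+$, so $X_s^+\in U_\tau$ for some $\tau$. Let $c$ be the last term of $s$. By the choice of $A$ and $H$, for each $u\in X_s^+$ there is a condition of the form
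\[q_u=r_u\cat(c,u,A_u,H_u)\cat(H(u),w,A,H)\]
with stem $s\cat u\cat H(u)$ which forces $\varphi$.

Shrink $X_s^+$ to $X\in U_\tau$ so that, for some $r$, $A^*$ and $H^*$, we have $r_u=r$, $A_u=A^*\rest u$ and $H_u=H^*\rest u$ for all $u\in X$. By (P3), $H^*\in K_w$. By (P2), the set
\[Y_0=\{u\in A^*:A^*\rest u\in F_u\}\]
is in $U_\sigma$ for $\sigma<\tau$, and the set
\[Y_1=\{u:X\rest u\text{ is $u$-positive}\}\]
is in $U_\sigma$ for $\sigma>\tau$. Choose $B\subseteq A'\cap(Y_0\cup X\cup Y_1)$ in $F_w$, and $H'\in K_w$ below both $H$ and $H^*$ on $B$. Let $r'$ be a common extension, with the same stem, of $r$ and the corresponding initial part of $q$. Then $q'=r'\cat(c,w,B,H')$ extends $p'$ and adds fewer points than $q$. We reach a contradiction by showing that $q'\Vdash\varphi$.

Given an extension of $q'$, consider its first point $u$ above $r'$ which is not in $Y_0$; possibly $u=w$. If $u\notin X$, then $X\rest u$ is $u$-positive, and we insert a member of $X$ into the block of $u$. So we may assume that there is a point $u\in X$ all of whose predecessors above $r'$ are in $Y_0$. Intersect the measure one sets of $u$ and of these predecessors with $A^*$. The resulting condition extends $q_u$.
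\end{proof}

\begin{lemma}\label{decide}
Let $b$ be a block with point $w$ above $\kappa_v^+$, and let $\varphi_i$, $i<\kappa_v$, be sentences. There is a direct extension $b'$ of $b$ such that, for each $i$, densely many $r\in\bbR(v)$ have the property that $r\cat b'$ decides $\varphi_i$.
\end{lemma}

\begin{proof}
Go through the pairs $(i,s)$, where $s$ is a stem of $\bbR(v)$. At each step, directly extend the current block, if possible, so that together with some $r$ of stem $s$ it decides $\varphi_i$. Let $b'$ be a lower bound of these blocks.

Given $r_0$ and $i$, Lemma \ref{prikry} yields $r_1\le r_0$ which decides $\varphi_i$ together with a direct extension of $b'$. So the step for $i$ and the stem of $r_1$ succeeded, say with $r_2$. Take a common extension of $r_1$ and $r_2$.
\end{proof}

\begin{theorem}\label{structure}
Let $G\subseteq\bbR(w^*)$ be generic, and let $\mathbf C$ be the set of points below $\delta$ that occur in $G$.
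\begin{enumerate}
\item For $v\in\mathbf C$, every subset of $\kappa_v$ in $V'[G]$ lies in $V'[G_v]$.
\item The uncountable cardinals below $\delta$ in $V'[G]$ are the $(\kappa_v^+)^{V'}$ for $v\in\mathbf C$, and the $\kappa_v$ for $v\in\mathbf C$ with $o(v)>0$.
\item In $V'[G]$, GCH holds below $\delta$, and $\delta$ is inaccessible.
\end{enumerate}
\end{theorem}

\begin{proof}
If a subset of $\kappa_v$ lies in $V'[G_w]$ for a point $w$ above $v$, then by Lemma \ref{decide} and genericity it lies in $V'[G_u]$ for some $u$ with $\kappa_v\le\kappa_u<\kappa_w$. This gives (1). By the size and chain condition of $\bbR(v)$, the cardinal $\kappa_v^+$ is preserved and $2^{\kappa_v}=\kappa_v^+$. The first point is collapsed to $\omega$, and the point following $v$ is collapsed to $\kappa_v^+$. This gives (2) and GCH.

It remains to see that $\delta$ is regular. Let $i:V'\to M$ be the ultrapower by $U^*$, and let $u=[\mathrm{id}]$. By (P1)--(P3), $\kappa_u=\delta$, $F_u=F_{w^*}$ and $K_u=K_{w^*}$. So we may identify $\bbR(u)^M$ with $\bbR(w^*)$.

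Suppose $p$ forces $\dot f:\gamma\to\delta$ to be cofinal, where $\gamma<\delta$. For each $\zeta<\gamma$, take a maximal antichain below $p$ deciding $\dot f(\zeta)$. Together with $p$, these antichains contain at most $\delta$ conditions. Index the last two components of their last blocks as $(A_x,H_x)$, $x\in V_\delta$. Choose $A\in F_{w^*}$ and $H\in K_{w^*}$ such that $v\in A_x$ and $H(v)\le H_x(v)$ whenever $v\in A$ and $x\in V_{\kappa_v}$. Put
\[b=(i(H)(u),\,i(w^*),\,i(A),\,i(H)).\]
Since $A\in U^*$, we have $u\in i(A)$. It follows that $q\cat b\le i(q)$ for each of our conditions $q$. By factorization, $p\cat b$ forces that the range of $i(\dot f)$ is contained in $\delta$. But $i(p)$ forces it to be cofinal in $i(\delta)$.
\end{proof}

\section{Graph colorings}\label{graphs}

Let $V''$ be $V'[G]$ cut off at its least inaccessible. It is a model of ZFC + GCH in which every uncountable limit cardinal is singular. We write $\Gamma\to\Delta$ if there is a graph homomorphism from $\Gamma$ to $\Delta$. This implies $\chi(\Gamma)\le\chi(\Delta)$.

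\subsection{Transfer}

\begin{lemma}\label{transfer}
Suppose $\theta=\theta^{<\theta}\ge\omega$ and $\diamondsuit_{\theta^+}(\cof(\theta))$ holds. Let $Q=\Col(\theta,\theta^+)$, and let $P_i$, $i<\theta$, be posets of size at most $\theta$. Suppose $K\subseteq\prod_iP_i$ meets every product of dense open sets.

Then there is a sequence $\la q_\zeta:\zeta<\theta^+\ra$ in $Q^\theta$, descending modulo bounded sets, with the following property. For all dense open $D_i\subseteq P_i\times Q$, there are $\zeta<\theta^+$ and $H\in K$ with $(H(i),q_\zeta(i))\in D_i$ for all $i$.
\end{lemma}

\begin{proof}
Start with the trivial conditions, and do nothing at successor stages. At a limit $\zeta$, take a cofinal sequence $\la\zeta_\gamma:\gamma<\cf\zeta\ra$. Let $q'(i)$ be the union of the longest descending initial segment of $\la q_{\zeta_\gamma}(i):\gamma<\min(i,\cf\zeta)\ra$. Then $q'$ is a lower bound modulo bounded sets.

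Put $q_\zeta=q'$ unless $\cf\zeta=\theta$, every $q'(i)$ lies in $\Col(\theta,\zeta)$, and the diamond sequence guesses dense open sets $D_i^\zeta\subseteq P_i\times\Col(\theta,\zeta)$. In that case the sets
\[\{c\in P_i:\exists q\le q'(i)\ (c,q)\in D^\zeta_i\}\]
are dense and open. Choose $H\in K$ meeting them, and witnesses $q_\zeta(i)$.

Now let $\la D_i:i<\theta\ra$ be given. For all $\zeta$ of cofinality $\theta$ in some club, the earlier $q_{\zeta'}$ take values in $\Col(\theta,\zeta)$, and each $D_i$ restricts to a dense subset of $P_i\times\Col(\theta,\zeta)$. At one such $\zeta$, these restrictions are guessed.
\end{proof}

\subsection{Successors of regular cardinals}

\begin{lemma}\label{regular}
In $V''$, if $\theta$ is regular and $\rho\le\theta$, then $\EH(\theta^+,\rho)\to\EH(\theta,\rho)$.
\end{lemma}

\begin{proof}
There is a point of $\mathbf C$ at some $\alpha$ which is collapsed to $\theta$ by a generic $d\subseteq\Col(\theta,\alpha)$. If $\theta>\omega$, then $\theta=\kappa_v^+$, where $v$ is the preceding point. If $\theta=\omega$, let $\bbR(v)$ stand for the trivial forcing. Let $\beta$ be the cardinal of the next point above $\alpha$, and let $e\subseteq\Col(\alpha^+,\beta)$ be the corresponding generic. Put $W=V'[e][d]$. By Theorem \ref{structure}, all vertices of $\EH(\theta^+,\rho)$ lie in $W[G_v]$.

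In $W$ we have $\theta^{<\theta}=\theta$, and $\diamondsuit_{\theta^+}(\cof(\theta))$ holds because $d$ is generic for a forcing of size $\alpha$. By Fact \ref{mcaloon}, $Q=\Col(\alpha,\alpha^+)^{V'}$ is equivalent in $W$ to $\Col(\theta,\theta^+)$. Theorem \ref{prepared} says that $Q$ adds an ultrafilter $U$ over $V'[e]$.

Every $F:\theta^+\to\theta$ in $W$ is constant on a set in $U$. Indeed, by the completeness of $U$, densely many conditions of $\Col(\theta,\alpha)$ force a single value of $\dot F$ on a set in $U$. Denote this constant by $\lim F$.

Apply Lemma \ref{transfer} in $W$ with trivial $P_i$. For each $F$, choose $\zeta$ such that every $q_\zeta(i)$ decides $\lim F$, and let $\Phi F(i)$ be the value decided. Suppose $R\in W$ is a binary relation on $\theta$ such that $R(F(\xi),F'(\xi))$ holds for all large $\xi$. Then $R(\lim F,\lim F')$ is forced. The conditions used for $F$ and $F'$ are eventually comparable, so $R(\Phi F(i),\Phi F'(i))$ holds for all large $i$.

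Finally, $\bbR(v)$ is $\theta$-c.c.\ and has size at most $\theta$ in $W$. So there are at most $\theta$ nice names for elements of $\rho$. Represent each vertex $f$ by a function $F\in W$ from $\theta^+$ to these names, and send $f$ to $\la\Phi F(i)^{G_v}:i<\theta\ra$. If $f$ and $f'$ are adjacent, some $p\in G_v$ forces $F(\xi)\ne F'(\xi)$ for all large $\xi$. Applying the previous paragraph to the relation $p\Vdash\sigma\ne\sigma'$, we see that the images are adjacent.
\end{proof}

\subsection{Successors of singular cardinals}

\begin{lemma}\label{singular}
In $V''$, let $\nu$ be singular. Then:
\begin{enumerate}
\item $\chi(\EH(\nu^+,\nu))\le\nu^+$;
\item $\EH(\nu^+,\rho)\to\EH(\cf\nu,\rho)$ for every $\rho<\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nu=\kappa_w$ for some $w\in\mathbf C$ with $o(w)>0$. Let $e$ be the generic collapse of the next point to $\nu^+$, and let $W=V'[e]$. All vertices of these graphs lie in $W[G_w]$. As $e$ adds no subsets of $\nu$, $w$ is still a point in $W$, with the same $\bbR(w)$. So Lemma \ref{decide} applies in $W$. Work there, let $Q=\Col(\nu,\nu^+)$, and let $\dot U$ name the ultrafilter given by $(*)_\nu$.

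The \emph{trunk} of a condition $r\cat(c,w,A,H)$ is $(r,c)$. There are $\nu$ trunks, and conditions with the same trunk are compatible. Let $\dot f$ name a function from $\nu^+$ to $\rho\le\nu$. For a trunk $s$ and $q\in Q$, say that \emph{$(s,q)$ gives $\dot f$ the value $i$} if
\[q\Vdash\{\xi<\nu^+:\text{some condition with trunk $s$ forces }\dot f(\xi)=i\}\in\dot U.\]
This relation persists when $r$, $c$ or $q$ is strengthened. Since $\dot U$ contains the cobounded sets, we have:
\begin{itemize}
\item[$(\dagger)$] Suppose $p$ forces that $\dot f$ and $\dot f'$ differ everywhere above a fixed ordinal, and $s$ is the trunk of an extension of $p$. Then no $(s,q)$ gives $\dot f$ and $\dot f'$ the same value.
\end{itemize}
Fix a name for each vertex. For adjacent vertices, there is a $p$ as in $(\dagger)$ in $G_w$.

(1) For each trunk $s$, choose if possible a pair $(q,i)$ such that $(s,q)$ gives $\dot f$ the value $i$. Color $f$ by this partial function on trunks, which we take in $W$. There are $(\nu^+)^\nu=\nu^+$ colors.

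Suppose adjacent $f,f'$ receive the same color, and take $p$ as in $(\dagger)$. For each $\xi$, some extension of $p$ decides $\dot f(\xi)$. There are only $\nu$ possibilities for its trunk and for the value. By completeness, one possibility is forced by some $q$ to occur on a set in $\dot U$. That trunk is in the domain of the common color, which contradicts $(\dagger)$.

(2) For $v\in\Pt_\nu$ with $\kappa_v>\rho$, let $D_v(\dot f)$ be the set of $(c,q)\in\Col(\kappa_v^+,\nu)\times Q$ such that $((r,c),q)$ gives $\dot f$ a value for densely many $r\in\bbR(v)$. This set is open, and we claim that it is dense.

Fix $(c,q)$. For each $\xi<\nu^+$, apply Lemma \ref{decide} to the sentences $\dot f(\xi)=i$ for $i<\rho$. We get a block $b_\xi$, with first component $c_\xi\le c$, such that $r\cat b_\xi$ decides the value of $\dot f(\xi)$ for densely many $r\in\bbR(v)$. Let $T_\xi$ be the partial function from $\bbR(v)$ to $\rho$ recording these values. Then $(c_\xi,T_\xi)\in V_\nu$. So some $q'\le q$ forces this pair to equal a fixed $(c',T)$ on a set in $\dot U$. Thus $(c',q')\in D_v(\dot f)$, proving the claim.

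Apply Lemma \ref{transfer} with $\theta=\nu$ and $K=K_w$, using $\Pt_\nu$ as the index set. For each vertex $f$, choose $\zeta$ and $H\in K_w$ with $(H(v),q_\zeta(v))\in D_v(\dot f)$ whenever $\kappa_v>\rho$. For $v\in\mathbf C$ with $\rho<\kappa_v<\nu$, genericity gives $r\in G_v$ such that $((r,H(v)),q_\zeta(v))$ gives $\dot f$ a value. Let $\Phi f(v)$ be such a value.

Suppose $f,f'$ are adjacent, with associated $\zeta,H$ and $\zeta',H'$. Take $p\in G_w$ as in $(\dagger)$, with last block $(c^p,w,A^p,H^p)$. For all sufficiently large $v\in\mathbf C$ below $\nu$:
\begin{itemize}
\item $v\in A^p$;
\item $H(v)$, $H'(v)$ and $H^p(v)$ have a common extension $c$, by (K2);
\item $q_\zeta(v)$ and $q_{\zeta'}(v)$ have a common extension $q$.
\end{itemize}
Take an extension of $p$ in $G_w$ in which $v$ occurs. Let $r\in G_v$ extend its part up to $v$, as well as the two conditions used to define $\Phi f(v)$ and $\Phi f'(v)$. Then $(r,c)$ is the trunk of an extension of $p$, and $((r,c),q)$ gives $\dot f$ and $\dot f'$ these two values. By $(\dagger)$, $\Phi f(v)\ne\Phi f'(v)$.

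Restricting each $\Phi f$ to a fixed cofinal set of order type $\cf\nu$ yields the homomorphism.
\end{proof}

\subsection{Galvin's problem}

\begin{theorem}\label{main}
In $V''$, $\chi(\EH(\lambda,\rho))\le\rho^+$ for every regular $\lambda$ and every infinite $\rho$.
\end{theorem}

\begin{proof}
Fix $\rho$, and argue by induction on $\lambda$. If $\lambda\le\rho$, the graph has only $2^\rho=\rho^+$ vertices. Otherwise $\lambda=\theta^+$ for some $\theta\ge\rho$, since there are no inaccessibles. If $\theta$ is regular, use Lemma \ref{regular} and the induction hypothesis. If $\theta$ is singular and $\rho<\theta$, use Lemma \ref{singular}(2) and the induction hypothesis. If $\theta=\rho$ is singular, use Lemma \ref{singular}(1).
\end{proof}

\begin{corollary}\label{galvin}
In $V''$, for every graph $\Gamma$ and every cardinal $\rho\le\chi(\Gamma)$, some induced subgraph of $\Gamma$ has chromatic number $\rho$.
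\end{corollary}

\begin{proof}
Suppose first that $\rho=\mu^+$ with $\mu$ infinite. Take the vertices to be ordinals, and let $\eta$ be least such that $\chi(\Gamma\rest\eta)>\mu$. Then $\eta$ is a limit. Let $\la\eta_i:i<\cf\eta\ra$ be increasing and cofinal in $\eta$. Choose proper colorings $c_i:\Gamma\rest\eta_i\to\mu$, and extend them arbitrarily to $\eta$. As in \cite{ErdosHajnal}, the map $x\mapsto\la c_i(x):i<\cf\eta\ra$ is a homomorphism from $\Gamma\rest\eta$ to $\EH(\cf\eta,\mu)$. By Theorem \ref{main}, $\chi(\Gamma\rest\eta)=\mu^+$.

If $\rho$ is finite, the de Bruijn--Erd\H os theorem gives a finite subgraph of chromatic number at least $\rho$, and we delete vertices from it one at a time. If $\rho$ is an infinite limit cardinal, choose for each cardinal $\mu<\rho$ an induced subgraph of chromatic number $\mu^+$. The subgraph induced on the union of their vertex sets has chromatic number $\rho$.
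\end{proof}

\section{Open Questions}\label{questions}

Galvin's counterexample for induced subgraphs uses a failure of GCH, while our model satisfies GCH.

\begin{question}
Does GCH imply that every graph has induced subgraphs of all smaller chromatic numbers? If not, does this statement have large cardinal strength?
\end{question}

We cut the universe at the least inaccessible because Lemmas \ref{regular} and \ref{singular} concern only successor cardinals.

\begin{question}
Is the conclusion of Theorem \ref{main} consistent with the existence of an inaccessible cardinal that is not weakly compact?
\end{question}

\end{document}
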